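\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\haar}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Homogeneous projections and horizontal planes]{Sharp projection theorems for homogeneous families, and unions of horizontal planes}
\author{Claude}
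\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study families of projections $\pi_t=P\rho(t)$, where $\rho$ is a graded representation of a nilpotent group and $P$ keeps the components of positive weight. When the kernel or the range of $P$ is a single weight space, we find the sharp almost sure lower bound for $\Hd\pi_t(A)$, for every value of $\Hd A$. For arbitrary $P$, we show that Marstrand's theorem holds for all Borel sets if and only if it holds for linear subspaces. These results apply to horospherical subgroups in all representations of semisimple groups, and the lower bounds persist for families which are only infinitesimally homogeneous.

As consequences, we obtain the sharp dimension bound for unions of horizontal $d$-planes in the Heisenberg group $\He^d$, and we prove a conjecture of Liu on projections to hyperplanes. The proof estimates the entropy of a multi-scale random walk. It uses neither decoupling nor Kakeya estimates.
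\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how much Hausdorff dimension can be lost under a typical member of a \emph{restricted} family of projections. We begin with families which are invariant under translations and dilations.

Let $U$ be a simply connected nilpotent Lie group with Haar measure $\haar$ and \emph{dilations} $\sigma_r$, $r>0$. These are automorphisms which act diagonally on the Lie algebra by positive powers of $r$. The basic example is $U=\R^d$ with $\sigma_rs=rs$. Let $V=\bigoplus_{j\in J}V_j$ be an orthogonal decomposition of a Euclidean space into non-zero \emph{levels}, where $J\subset\R$ is finite. Let $D_r$ act on $V_j$ as multiplication by $r^j$. A subspace $W$ is \emph{graded} if it is the sum of the spaces $W_j:=W\cap V_j$, and then we write
\[
W_-:=\bigoplus_{j\le0}W_j,\qquad W_+:=\bigoplus_{j>0}W_j .
\]
We assume that $V_\pm\neq\{0\}$, and denote by $P$ the orthogonal projection to $V_+$.

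\begin{definition}[Homogeneous families]
A \emph{graded representation} is a continuous homomorphism $\rho\colon U\to GL(V)$ with $\rho(\sigma_rs)=D_r\rho(s)D_r^{-1}$. Its \emph{homogeneous family} is $\pi_t:=P\rho(t)$, $t\in U$. A \emph{submodule} is a graded $\rho(U)$-invariant subspace. For $0\le\alpha\le\dim V$, set
\[
f_\rho(\alpha):=\min_{W\text{ submodule}}\max\{\dim W_+,\ \alpha-\dim W_-\}.
\]
\end{definition}

For example, let $V$ be a representation of a semisimple Lie group, let the $V_j$ be the weight spaces of an $\R$-diagonalisable one-parameter subgroup, and let $U$ be the expanding horospherical subgroup. Since the labels $j$ may be shifted, $P$ can be the projection to the weights above any given threshold. Our main result is the following.

\begin{thm}\label{main}
Assume that the graded representation $\rho$ satisfies one of these conditions:
\begin{itemize}
\item[(a)] $V_-$ is a single level;
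\item[(b)] $V_+$ is a single level;
\item[(c)] every submodule $W$ with $W_-\neq\{0\}$ contains $V_+$.
\end{itemize}
Then, for every Borel set $A\subset V$,
\[
\Hd\pi_t(A)\ge f_\rho(\Hd A)\quad\text{for $\haar$-a.e. }t\in U.
\]
The bound is sharp: for every $\alpha\in[0,\dim V]$ there is a compact set $A$ with $\Hd A=\alpha$ and $\Hd\pi_t(A)\le f_\rho(\alpha)$ for all $t\in U$.
\end{thm}

Thus the problem is solved, in every representation, for the projections \emph{onto the top} and \emph{along the bottom} weight space. Condition (c) turns out to be necessary for a theorem of Marstrand type, which gives a criterion valid without any hypothesis on $P$.

\begin{cor}\label{criterion}
For an arbitrary homogeneous family, the following are equivalent.
\begin{itemize}
\item[(i)] Every Borel set $A\subset V$ satisfies $\Hd\pi_t(A)=\min\{\Hd A,\dim V_+\}$ for a.e. $t$.
\item[(ii)] Every linear subspace $A\subset V$ has this property.
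\item[(iii)] Condition \textup{(c)} holds.
\end{itemize}
\end{cor}

\begin{remark}
The conjectures of F\"assler and Orponen \cite{FO14} on curved families in $\R^3$ were proved in \cite{KOV,PYZ} for projections to lines, and by Gan, Guo, Guth, Harris, Maldague, and Wang \cite{G6} for projections to planes. Gan, Guo, and Wang \cite{GGW} used decoupling to treat the osculating spaces of a non-degenerate curve in any dimension. The model for their theorem is an irreducible representation of $SL(2,\R)$, which satisfies (c). Related results of Marstrand type appear in \cite{OL,Za2}.

When dimension \emph{is} lost, the closest earlier results are the sharp bounds of Zahl \cite{Za1} and Gan \cite{Gan} for unions of lines and affine planes, which fall under both (a) and (b). A bound for general families in terms of the number of parameters is given in \cite{JJK}. The problem for intermediate ranks is described as largely open in the recent papers \cite{CSWZ,Liu}; the first of these proves Marstrand's theorem for measures which avoid Schubert cycles at all scales. Projections in representations are also a tool in effective equidistribution, see \cite{LM}. For general irreducible representations, Lin \cite{Lin} works with a ``no-loss'' estimate and an $\epsilon$-improvement on the top weight space. Case (b) gives the optimal exponent for that projection.
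\end{remark}

The proof only needs homogeneity in the limit of small scales. Let $T\subset U$ be open, let $g\colon T\to GL(V)$ be continuous, and put $\pi_t:=Pg(t)$.

\begin{definition}
The map $g$ has \emph{tangent representations} if, for every $t_0\in T$, the limit
\begin{equation}\label{tangent}
\rho_{t_0}(s):=\lim_{r\to0,\ t\to t_0}D_r^{-1}\,g(\sigma_r(s)t)\,g(t)^{-1}D_r
\end{equation}
exists, locally uniformly in $s\in U$.
\end{definition}

The limit is automatically a graded representation. If $g=\rho$ is a graded representation, then $\rho_{t_0}=\rho$ for all $t_0$.

\begin{thm}\label{general}
Assume that $g$ has tangent representations, and that one of \textup{(a)}, \textup{(b)}, \textup{(c)} holds for all of them. Then, for every Borel set $A\subset V$,
\[
\Hd\pi_t(A)\ge f_{\rho_t}(\Hd A)\quad\text{for $\haar$-a.e. }t\in T.
\]
\end{thm}

A single-scale version, with a polynomially small exceptional set, is Theorem \ref{discrete} below.

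\begin{remark}
Theorem \ref{general} applies to \emph{every} real-analytic family of projections, since such a family has two natural gradings, one of type (a) and one of type (b); see Remark \ref{filtrations}. Two questions are left open. First, a non-homogeneous family may obey a better bound than its tangent representations do, and we do not determine that bound. Second, we do not know whether Theorem \ref{main} holds when $V_-$ and $V_+$ both have several levels and (c) fails.
\end{remark}

\subsection{Horizontal planes and other applications}

F\"assler and Orponen \cite{FO23} deduced from \cite{G6} that an $\alpha$-dimensional family of horizontal lines in $\He^1$ has a union of dimension $\min\{\alpha+1,3\}$. This settled the Kakeya problem for $SL(2)$ lines, as did the independent work of Katz, Wu, and Zahl \cite{KWZ}. We extend their theorem to $\He^d=\R^d\times\R^d\times\R$, with the product
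\[
(x,y,u)\ast(x',y',u')=\big(x+x',\,y+y',\,u+u'+\tfrac12(x\cdot y'-x'\cdot y)\big).
\]
A \emph{horizontal $d$-plane} is a left coset of a $d$-dimensional linear subgroup contained in $\{u=0\}$. Those which are graphs over the $y$-variable have the form
\[
\ell_{(S,b,c)}=\{(Sy+b,\,y,\,\tfrac12b\cdot y+c):y\in\R^d\},
\]
where $S$ is a symmetric matrix, $b\in\R^d$, and $c\in\R$. We identify a plane with its parameter $(S,b,c)$. All dimensions refer to Euclidean metrics.

\begin{cor}\label{heis}
Let $\mathcal L$ be a non-empty Borel family of such planes, with $\Hd\mathcal L=\alpha$. Then
\[
\Hd(\cup\mathcal L)\ge d+\min\Big\{\alpha,\ \min_{1\le l\le d}\max\big\{l+1,\ \alpha-\tfrac{l(l+1)}2\big\}\Big\},
\]
and this is sharp for every $\alpha$. In particular, the union has dimension $2d+1$ as soon as $\alpha\ge d(d+1)/2+1$.
\end{cor}

The case $k=1$ of the next statement is the theorem of Zahl and Gan mentioned above.

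\begin{cor}\label{graphs}
Let $A$ be a non-empty Borel set of polynomial maps $\R^d\to\R^m$ of degree at most $k$, where $k\ge1$. Write $N=\binom{d+k}{k}$, and assume that $\Hd A=lN+u$, where $l\in\{0,\ldots,m-1\}$ and $0\le u\le N$. Then the union of the graphs has dimension at least $d+l+\min\{u,1\}$, and this is sharp.
\end{cor}

Our last application proves a conjecture stated by Liu \cite{Liu}. Liu assumes that $d\ge4$ and that $\Sigma$ has sectional curvature greater than $1$, which implies our hypothesis by the Gauss equation.

\begin{cor}\label{hyperplanes}
Let $d\ge3$, and let $\Sigma$ be a $C^2$ hypersurface in $S^{d-1}$ whose second fundamental form is nowhere zero. If $A\subset\R^d$ is Borel, then for $\mathcal H^{d-2}$-a.e. $x\in\Sigma$, the orthogonal projection of $A$ to $x^\perp$ has dimension $\min\{\Hd A,d-1\}$.
\end{cor}

\subsection{Ingredients of the proof}

If the projections of a set are too small, then their fibres are large, and we can jump between distant points of one fibre. We run a random walk which alternates such jumps with changes of the parameter $t$, at finer and finer scales. The walk is stationary, so it never leaves the set. After the directions of the jumps have been frozen, its displacement at each scale is close to an explicit polynomial in the parameters. This forces the projection to have full entropy along the submodule generated by the jumps (Proposition \ref{walk}). The second ingredient is a choice of scale and of jumps for which this submodule is too large.

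The walk is an entropy version of Christ's method of refinements \cite{Ch}, see also \cite{TW}. Freezing directions and then adding up the contributions of many scales is the idea behind Guth's proof of the multilinear Kakeya inequality \cite{Gu}, and is related to the local entropy averages of \cite{HS}. The alternative between small fibres and transversal fibres appears in \cite{Za1}, and an anisotropic induction on scales in \cite{KWZ}.

\section{Proofs concerning homogeneous and smooth families}

Here we derive the other statements of the introduction from Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is Theorem \ref{general} with $g=\rho$. For sharpness, let $W$ attain the minimum defining $f_\rho(\alpha)$, and note that $\pi_t(W)=W_+$ for all $t$. If $\alpha\le\dim W$, take any compact $\alpha$-dimensional set $A\subset W$. Otherwise, let $A$ be the sum of the unit ball of $W$ and a compact set $C\subset W^\perp$ whose Hausdorff and box dimensions equal $\alpha-\dim W$. Then $\pi_t(A)\subset W_++\pi_t(C)$, and this set has dimension at most $\alpha-\dim W_-$.
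\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Under (c) we have $f_\rho(\alpha)=\min\{\alpha,\dim V_+\}$, so (iii) implies (i). Clearly (i) implies (ii). If $W$ is a submodule with $W_-\ne\{0\}$, then $\pi_t(W)=W_+$ has smaller dimension than $W$. So (ii) forces $W_+=V_+$.
\end{proof}

When $U=\R^d$, the slicing inequality \cite[Theorem 7.7]{Ma} turns Theorem \ref{main} into
\begin{equation}\label{union}
\Hd\{(t,\pi_tx):t\in\R^d,\ x\in A\}\ge d+f_\rho(\Hd A),\qquad A\neq\emptyset.
\end{equation}
The examples above give equality, because for them the set on the left lies in a locally Lipschitz image of $\R^d\times W_+$ or $\R^d\times W_+\times C$.

The next two proofs use the space $V$ of polynomial maps of degree at most $k$, with $\rho(t)p=p(\cdot+t)$. If the homogeneous polynomials of degree $i$ are placed on level $h+1-i$, then $\rho$ is graded, and $\pi_tp$ is the $h$-jet of $p$ at $t$.

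\begin{proof}[Proof of Corollary \ref{heis}]
The diffeomorphism $(x,y,u)\mapsto(y,x,u+\frac12x\cdot y)$ maps $\ell_{(S,b,c)}$ to $\{(y,\nabla p(y),p(y))\}$, where $p(y)=\frac12y\cdot Sy+b\cdot y+c$. We are therefore in the setting of \eqref{union} with $k=2$ and $h=1$, and (a) holds. Submodules with $W_-=\{0\}$ contribute the value $\alpha$ to $f_\rho(\alpha)$. Otherwise, let $L\subset\R^d$ be the span of the ranges of the matrices in $W_-$, and let $l=\dim L\ge1$. Then $\dim W_-\le l(l+1)/2$. Since $W$ is closed under differentiation, it contains the constants and the forms $b\cdot y$ with $b\in L$, so $\dim W_+\ge l+1$. Both bounds are attained by the polynomials depending on only $l$ variables. This gives the stated formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{graphs}]
Take $h=0$, so that (b) holds. A submodule $W$ consists of maps with values in $W_+$, and all such maps form a submodule. Hence $f_\rho(\alpha)=\min_{0\le i\le m}\max\{i,\alpha-i(N-1)\}$. For $\alpha=lN+u$ this equals $l+\min\{u,1\}$. Apply \eqref{union}.
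\end{proof}

\begin{proposition}\label{smooth}
Let $U=\R^d$, $\sigma_rs=rs$, and $J\subset\mathbb Z$. Assume that $g$ is $C^1$, and that $B_s(t):=(\partial_sg)(t)g(t)^{-1}$ maps $V_i$ into $\bigoplus_{j\le i+1}V_j$ for all $i,s,t$. Then $g$ has tangent representations $\rho_t(s)=\exp N_s(t)$, where $N_s(t)$ consists of the blocks $V_i\to V_{i+1}$ of $B_s(t)$.
\end{proposition}

\begin{proof}
The matrix $\Gamma(u)=D_r^{-1}g(t+urs)g(t)^{-1}D_r$ solves
\[
\Gamma'(u)=rD_r^{-1}B_s(t+urs)D_r\,\Gamma(u),\qquad\Gamma(0)=I.
\]
In the coefficient, the block $V_i\to V_j$ of $B_s$ is multiplied by $r^{1+i-j}$. The coefficient therefore tends to $N_s(t_0)$, uniformly for $u\in[0,1]$ and bounded $s$. Consequently $\Gamma(1)\to\exp N_s(t_0)$.
\end{proof}

\begin{remark}\label{filtrations}
The hypothesis says that the derivative of a section of $F^i_t:=g(t)^{-1}\bigoplus_{j\le i}V_j$ is a section of $F_t^{i+1}$. An analytic family of linear maps $\pi_t$ has two such flags with $F^0_t=\ker\pi_t$, on an open set of full measure where all the ranks below are locally constant.

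For the first, let $F_t^{-1}=\{0\}$, and let $F^i_t$, $i\ge0$, be spanned by the derivatives of order at most $i$ of the sections of $\ker\pi_t$; when these spaces stop growing, end the flag with $V$. For the second, let $F_t^1=V$, and let $F^{-i}_t$ be the common kernel of the derivatives of $\pi_t$ of order at most $i$; when these spaces stop shrinking, end the flag with $\{0\}$. Local frames adapted to these flags satisfy (a) and (b), respectively. Similarly, the Frenet frame of a non-degenerate curve satisfies (c), which recovers the almost sure theorem of \cite{GGW}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{hyperplanes}]
Let $\phi$ be a local $C^2$ parametrisation of $\Sigma$. Choose a $C^1$ orthonormal frame $\phi,e_1,\ldots,e_{d-2},\nu$, with the $e_i$ tangent to $\Sigma$. Let $g(t)$ have these vectors as its rows, with $\phi$ on level $0$, the $e_i$ on level $1$, and $\nu$ on level $2$. Up to an isometry, $Pg(t)$ is the projection to $\phi(t)^\perp$. Proposition \ref{smooth} applies, since $\partial_s\nu\cdot\phi=-\nu\cdot\partial_s\phi=0$. The blocks $V_0\to V_1$ are the vectors $(-e_i\cdot\partial_s\phi)_i$, and these span $V_1$. The blocks $V_1\to V_2$ have entries $\partial_s\nu\cdot e_i$, and these do not all vanish. Thus (c) holds.
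\end{proof}

\section{Proofs concerning the random walk}

From now on, $g$ has tangent representations. We first check their basic properties. With $t'=\sigma_r(s)t$, we have
\[
g(\sigma_r(s's)t)g(t)^{-1}=[g(\sigma_r(s')t')g(t')^{-1}]\,[g(t')g(t)^{-1}],
\]
so $\rho_{t_0}$ is a homomorphism. Replacing $r$ by a constant multiple in \eqref{tangent} shows that it is graded. In particular, the Lie algebra of $U$ raises levels, and $\rho_{t_0}$ is polynomial in exponential coordinates. Since the limit \eqref{tangent} is joint in $(r,t)$, the map $t\mapsto\rho_t$ is continuous.

Logarithms are in base $2$. We write $H$ for Shannon entropy and $I$ for mutual information. Fix orthonormal bases of the levels. For $y\in V_j$ and $a\in\R$, let $[y]_a$ be the dyadic cube of side $2^{-\lfloor a\rfloor}$ containing $y$. If $y$ has several components and $a=(a_j)$, we put $[y]_a=([y_j]_{a_j})_j$; a single number stands for a constant vector.

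Equip $U$ with the quasi-metric $|t't^{-1}|$, where $|\cdot|$ is a homogeneous quasi-norm. Balls of radius $r$ have measure $cr^q$ for some $c,q>0$. By \cite{HK}, there are Borel partitions $\cQ_k$, $k\ge0$, getting finer as the real parameter $k$ grows, whose \emph{cubes} contain and are contained in balls of radius $\sim2^{-k}$. Let $[t]_k$ be the cube of $\cQ_k$ containing $t$.

In the rest of the paper, all objects depend on an integer $n$ which tends to infinity along a sequence. Limits and $o(\cdot)$ refer to $n$, and implicit constants do not depend on it. Convergence of random variables always means uniform convergence.

\begin{definition}
Let $t_0\in T$, and let $\mu=\mu_n$ be probability measures on the unit ball of $V$. A \emph{configuration} is a random tuple $\omega=(t,X^0,\ldots,X^p)\in T\times V^{p+1}$, with $p$ fixed, such that
\begin{itemize}
\item[(C1)] $t\to t_0$;
\item[(C2)] the law of each $(t,X^i)$ is at most $2^{o(n)}\,\haar\times\mu$;
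\item[(C3)] the \emph{jumps} $\Delta^i:=g(t)(X^i-X^0)$ satisfy $|P\Delta^i|\lesssim2^{-n}$.
\end{itemize}
It has \emph{shape} $(b_j)_{j\le0}$ if the numbers $b_j=b_j(n)$ satisfy $b_j/n\to\bar b_j\in[0,1]$, and $2^{b_j}\Delta^i_j\to z^i_j$ for some constant vectors $z^i_j\in V_j$. In this case we define
\[
c(\tau):=\min_{j\le0}(\bar b_j-j\tau),\qquad\tau\ge0,
\]
and say that the level $\ell$ \emph{leads} on an interval if it is the only minimiser throughout that interval. We also write $Y:=\pi_tX^0$, $\rho:=\rho_{t_0}$, and
\[
E^\ell:=\spa\{P\rho(s)z^i_\ell:s\in U,\ 1\le i\le p\}.
\]
\end{definition}

Note that $E^\ell=W_+$, where $W$ is the submodule generated by $z_\ell^1,\ldots,z^p_\ell$. In particular, $E^\ell$ is graded.

\begin{proposition}\label{walk}
Consider a configuration with a shape, and assume that $\ell$ leads on $[\tau_1,\tau_2]\subset(0,\infty)$. Define
\[
a_j(k):=\min\{b_\ell+(j-\ell)k,\ n-\sqrt n\},\qquad j>0.
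\]
Let $F\subset E^\ell$ be a graded subspace, and let $Y^F$ be the orthogonal projection of $Y$ to $F^\perp$. Fix $M\ge1$, and let $k_1<\cdots<k_{R+1}$ be a progression of step $M$ in $[\tau_1n,\tau_2n]$. Then
\begin{multline}\label{walkbound}
\sum_{\nu=1}^RH\big([Y]_{a(k_{\nu+1})}\mid t,[Y]_{a(k_\nu)},[Y^F]_{a(k_{\nu+1})}\big)\\
\ge\sum_{j>0}\dim F_j\cdot\big(a_j(k_{R+1})-a_j(k_1)\big)-\frac{Cn}M-o(n),
\end{multline}
where $C$ does not depend on $M$. Consequently,
\begin{equation}\label{walkcor}
H\big([Y]_{a(\tau_2n)}\mid t,[Y]_{a(\tau_1n)}\big)\ge\sum_{j>0}\dim E^\ell_j\cdot\big(a_j(\tau_2n)-a_j(\tau_1n)\big)-o(n).
\end{equation}
\end{proposition}

\begin{proof}
To get \eqref{walkcor} from \eqref{walkbound}, take $F=E^\ell$, use the chain rule, and let $M\to\infty$ after $n\to\infty$. We turn to \eqref{walkbound}. Write $E=E^\ell$ and $z^i=z^i_\ell$; we may assume that $E\ne\{0\}$. Implicit constants below are independent of $M$, while $o(\cdot)$ terms may depend on it. Note that $R\lesssim n/M$.

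\emph{Step 1: a small ball estimate.} For an integer $N$ and $\mathbf s=(s_{i,h},s'_{i,h})\in U^{2Np}$, put
\[
\Phi(\mathbf s):=\sum_{i=1}^p\sum_{h=1}^NP\big(\rho(s_{i,h})-\rho(s'_{i,h})\big)z^i\in E.
\]
Let $B\subset U$ be a Euclidean cube in exponential coordinates, so large that $\sigma_{2^k}(t't^{-1})\in B$ whenever $[t]_k=[t']_k$. The image under $\Phi$ of Haar measure on $B^{2Np}$ has Fourier transform
\[
\prod_{i=1}^p\Big|\int_B\exp\big(\sqrt{-1}\,\langle\xi,\rho(s)z^i\rangle\big)\,d\haar(s)\Big|^{2N},\qquad\xi\in E.
\]
The phases are polynomials vanishing at the identity, and for $\xi\ne0$ they are not all zero. So one of them has a non-constant coefficient of size $\gtrsim|\xi|$. By van der Corput's estimate \cite[Proposition 2.1]{SW}, its integral is $O(|\xi|^{-1/D})$, where $D$ is the degree of $\rho$. We fix $N$ so large that the Fourier transform is integrable. Then the image measure has bounded density on $E$. Hence, for all $y_j\in V_j$ and $l_j\ge0$,
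\begin{equation}\label{smallball}
\haar^{2Np}\{\mathbf s\in B^{2Np}:|\Phi(\mathbf s)_j-y_j|\lesssim2^{-l_j}\text{ for all }j>0\}\lesssim2^{-\sum_jl_j\dim E_j}.
\end{equation}

\emph{Step 2: the walk.} An \emph{$(i,k)$-move} replaces the current state $\omega$ by a fresh sample from the conditional law of the configuration given $(X^i,[t]_k)$. It preserves $X^i$, the cube $[t]_k$, and the law of $\omega$. Starting from a sample of the configuration, we perform $R$ blocks of moves. In block $\nu$ we do the following $N$ times for each $i=1,\ldots,p$: a $(0,k_\nu)$-move, and then an $(i,k_\nu)$-move. The block ends with one more $(0,k_\nu)$-move, called its \emph{closing move}. After block $R$, we make a last $(0,k_{R+1})$-move.

Let $(t^*,Y^*)$ be the final value of $(t,Y)$. It has the same law as $(t,Y)$, so it suffices to prove \eqref{walkbound} for this pair. Let $\cF_\nu$ be the history up to the end of block $\nu$, where $\cF_0$ is the initial state. As the partitions are nested, every parameter visited from the end of block $\nu-1$ onwards lies in $[t^*]_{k_\nu}$.

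Let $K$ be a large integer, to be chosen in Step 5 independently of $M$. Let $\Theta_\nu$ be the list of the cubes $[t]_{k_\nu+KM}$ produced by the $2Np$ non-closing moves of block $\nu$.

\emph{Step 3: the parameters are nearly uniform, even given $t^*$.} We claim that
\begin{equation}\label{uniform}
\sum_{\nu=1}^Rd_\nu\le O(R)+o(n),\qquad\text{where }d_\nu:=2NpqKM-H(\Theta_\nu\mid\cF_{\nu-1},t^*).
\end{equation}
For $0\le k\le k'$, define
\[
\df_i(k,k'):=q(k'-k)-H([t]_{k'}\mid[t]_k,X^i).
\]
This quantity is additive over adjacent intervals, and it is at least $-O(1)$ by counting subcubes. Condition (C2) gives $H([t]_k\mid X^i)\ge qk-o(n)$, so $\df_i(0,k)\le o(n)$ uniformly in $k$. It follows that the sum of $\df_i$ over at most $R$ non-overlapping intervals is at most $O(R)+o(n)$. The intervals $[k_\nu,k_\nu+KM]$ split into $K$ such collections.

Given the whole past, the cube $[t]_{k+KM}$ produced by an $(i,k)$-move has entropy $qKM-\df_i(k,k+KM)$. By the chain rule,
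\begin{equation}\label{forward}
\sum_\nu\big(2NpqKM-H(\Theta_\nu\mid\cF_{\nu-1})\big)\le O(R)+o(n).
\end{equation}

It remains to account for $t^*$. Take $k_\infty>k_{R+1}$, and put $Q=[t^*]_{k_\infty}$ and $h_\nu=H(Q\mid\cF_\nu)$. Let $\cF'_\nu$ be the history just before the closing move of block $\nu$. This move produces the cube $[t^*]_{k_{\nu+1}}$, which is determined both by $Q$ and by $\cF_\nu$. Therefore
\[
H(Q\mid\cF'_\nu)\ge qM-\df_0(k_\nu,k_{\nu+1})+h_\nu.
\]
Since $\Theta_\nu$ is determined by $\cF_\nu'$, we obtain
\[
I(\Theta_\nu;Q\mid\cF_{\nu-1})\le h_{\nu-1}-h_\nu-qM+\df_0(k_\nu,k_{\nu+1}).
\]
Moreover $h_0\le q(k_\infty-k_1)+O(1)$ and $h_R=q(k_\infty-k_{R+1})-\df_0(k_{R+1},k_\infty)$. Summing,
\[
\sum_\nu I(\Theta_\nu;Q\mid\cF_{\nu-1})\le\df_0(k_1,k_\infty)+O(1)\le o(n),
\]
uniformly in $k_\infty$. Letting $k_\infty\to\infty$ replaces $Q$ by $t^*$, by martingale convergence. Together with \eqref{forward}, this proves \eqref{uniform}.

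\emph{Step 4: the displacement.} An $(i,k)$-move from $\omega$ to $\omega'$, with parameters $t$ and $t'$, changes $X^0$ by
\[
g(t)^{-1}\Delta^i(\omega)-g(t')^{-1}\Delta^i(\omega').
\]
Suppose that $i\ge1$ and that the move belongs to block $\nu$. Write $k=k_\nu$, $r=2^{-k}$, and $t^*=\sigma_r(s)t$, so that $s\in B$. Since $\ell$ leads on $[\tau_1,\tau_2]$, the $V_-$-component of the jump satisfies $2^{b_\ell-\ell k}D_r^{-1}\Delta^i_-\to z^i$, uniformly in $\nu$. By \eqref{tangent}, (C1), and (C3),
\[
g(t^*)g(t)^{-1}\Delta^i(\omega)=2^{-b_\ell+\ell k}D_r\big(\rho(s)z^i+o(1)\big)+O(2^{-n}).
\]
The same formula holds for $\omega'$.

Let $\mathbf s_\nu\in B^{2Np}$ list the points $s$ obtained from the non-closing moves of block $\nu$, and define $\Psi_\nu\in E$ by
\[
(\Psi_\nu)_j:=2^{-b_\ell-(j-\ell)k_\nu}\Phi(\mathbf s_\nu)_j.
\]
Let $Y_\nu$ be the image under $\pi_{t^*}$ of the value of $X^0$ at the end of block $\nu$. Thus $Y_R=Y^*$, and we have shown that
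\[
(Y_\nu-Y_{\nu-1}-\Psi_\nu)_j=o\big(2^{-b_\ell-(j-\ell)k_\nu}\big)+O(2^{-n}),\qquad j>0.
\]
We add these relations over the blocks $\nu,\ldots,R$. The terms $(\Psi_{\nu'})_j$ with $\nu'>\nu$ are dominated by a geometric series, because $j>\ell$. Also $R2^{-n}\lesssim2^{-n+\sqrt n}$. Hence, for $n$ large in terms of $M$,
\begin{equation}\label{displacement}
|(\Psi_\nu)_j|\lesssim2^{-a_j(k_\nu)},\qquad|(Y^*-Y_{\nu-1}-\Psi_\nu)_j|\lesssim2^{-a_j(k_{\nu+1})}.
\end{equation}

\emph{Step 5: the entropy of one block.} Fix $\nu$, and abbreviate $a=a(k_\nu)$, $a'=a(k_{\nu+1})$, and $l_j=a'_j-a_j\in[0,(j-\ell)M]$. Let $\cG=(\cF_{\nu-1},t^*)$, which determines $Y_{\nu-1}$. Since $\Psi_\nu\in E$, the bounds \eqref{displacement} imply
\begin{equation}\label{upper}
H([Y^*]_a\mid\cG)\lesssim1,\qquad H([(Y^*)^F]_{a'}\mid\cG)\le\sum_jl_j(\dim E_j-\dim F_j)+O(1).
\end{equation}

Now fix the values of $\cG$ and $[Y^*]_{a'}$. By \eqref{displacement}, each $\Phi(\mathbf s_\nu)_j$ is confined to a ball of radius $O(2^{-l_j})$. (If $l_j>0$, then $a_j=b_\ell+(j-\ell)k_\nu$; if $l_j=0$, there is nothing to prove.) The possible values of $\Theta_\nu$ correspond to disjoint sets of points $\mathbf s\in B^{2Np}$. Each of these sets has measure $\gtrsim2^{-2NpqKM}$ and Euclidean diameter $\lesssim2^{-\theta KM}$, where $\theta>0$ is the least exponent of the dilations. Choose $K$ with $\theta K\ge\max_j(j-\ell)$. Then $\Phi_j$ varies by $O(2^{-l_j})$ on each such set. By \eqref{smallball}, the number of values of $\Theta_\nu$ which remain possible is
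\[
\lesssim2^{2NpqKM-\sum_jl_j\dim E_j}.
\]
It follows that
\[
H([Y^*]_{a'}\mid\cG)\ge H(\Theta_\nu\mid\cG)-H(\Theta_\nu\mid\cG,[Y^*]_{a'})\ge\sum_jl_j\dim E_j-d_\nu-O(1).
\]
Conditioning on $\cG$ can only decrease the $\nu$th term of \eqref{walkbound}. Subtracting the two quantities in \eqref{upper}, we find that this term is at least $\sum_jl_j\dim F_j-d_\nu-O(1)$. Sum over $\nu$ and use \eqref{uniform}.
\end{proof}

\section{Proofs concerning general families}

We deduce Theorem \ref{general} from the following single-scale statement. For a measure $\mu$ on $V$, write
\[
p_k(t,x):=\mu\{x':[\pi_tx']_k=[\pi_tx]_k\}.
\]

\begin{thm}\label{discrete}
Let $g$ be as in Theorem \ref{general}. Let $T_0\subset T$ be compact, let $\alpha\in[0,\dim V]$, and assume that $f_{\rho_t}(\alpha)\ge\beta$ for all $t\in T_0$. For every $\epsilon>0$ there is $\eta>0$ such that the following holds for all large $n$. If $\mu$ is a probability measure on the unit ball with $\mu(B(x,r))\le2^{\eta n}r^\alpha$ for all $x\in V$ and $r\ge2^{-n}$, then
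\[
(\haar\times\mu)\{(t,x)\in T_0\times V:p_n(t,x)\ge2^{-(\beta-\epsilon)n}\}\le2^{-\eta n}.
\]
\end{thm}

\begin{proof}
Suppose not. Then $0<\epsilon\le\beta\le\alpha$, and there are counterexamples along a sequence $n\to\infty$, with $\eta\to0$. Put
\[
e:=\lfloor\alpha-\beta\rfloor,\qquad\lambda:=\beta-\epsilon/2,\qquad\gamma:=\epsilon/8,\qquad\kappa:=\gamma/\dim V.
\]
By the definition of $f_{\rho_t}$, every submodule $W$ of $\rho_t$, $t\in T_0$, satisfies
\begin{equation}\label{algebra}
\dim W_-\ge e+1\quad\Longrightarrow\quad\dim W_+\ge\beta.
\end{equation}

To \emph{refine} will mean to condition on an event of probability at least $n^{-O(1)}$, and to pass to a subsequence. This preserves (C1)--(C3). By refining, we can make a random variable with $n^{O(1)}$ values deterministic. We can also make a bounded random vector converge to a constant, by conditioning on a suitable cube of side $1/n$.

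\emph{Step 1: choice of scale.} For each $(t,x)$ in the exceptional set, let $n_1\in\{0,\ldots,n\}$ be the least maximiser of $2^{\lambda k}p_k(t,x)$. The maximum is at least $2^{\epsilon n/2}$, so $n_1\gtrsim n$. One value of $n_1$ occurs on a set of measure $2^{-o(n)}$. After renaming this value $n$, we find that
\[
G:=\{(t,x)\in T_0\times V:\ p_n\ge2^{-\lambda n}\text{ and }p_k\le2^{\lambda(n-k)}p_n\text{ for }k=0,\ldots,n\}
\]
has measure at least $2^{-o(n)}$. Let $(t,X)$ have law $\mathbb P$, the normalised restriction of $\haar\times\mu$ to $G$. Write $g(t)X=Y+Z$ with $Y\in V_+$ and $Z\in V_-$. We call $(t,[Y]_n)$ the \emph{fibre}.

Given $t$ and $[Y]_k$, the definition of $G$ leaves at most $2^{\lambda(n-k)}$ possibilities for $[Y]_n$. Therefore, for \emph{every} law of $(t,X)$ carried by $G$,
\begin{equation}\label{slow}
H([Y]_n\mid t,[Y]_{un})\le\lambda(1-u)n+O(1),\qquad0\le u\le1.
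\end{equation}
Also, $G$ is a union of whole fibres. So, conditionally on the fibre, $X$ is distributed as the normalised restriction of $\mu$ to a set of measure at least $2^{-\lambda n}$. Since $\alpha-\lambda\ge e+4\gamma$, the hypothesis on $\mu$ gives
\begin{equation}\label{fibre}
\mathbb P([Z]_n=Q\mid t,[Y]_n)\le2^{-(e+3\gamma)n}
\end{equation}
for all cubes $Q$ and all large $n$. We will use \eqref{fibre} to build a configuration which violates \eqref{slow}.

\emph{Step 2: cases \textup{(a)} and \textup{(c)}.} Fix integers $w_j\ge0$, $j\le0$, with $\sum_jw_j\le e$. In case (a) we take the only $w_j$ to be $e$. In case (c) we take $w_j=0$ for all $j$.

For a vector $b=(b_j)_{j\le0}$ of integers in $[0,n]$, a \emph{$b$-box} is a level set of $[Z]_b$. In each fibre, with its conditional probability $\mathbb P'$, we remove \emph{pieces} as follows. While the remaining set $S$ has $\mathbb P'(S)\ge1/2$, choose $b$ and a $b$-box $Q$ which maximise
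\[
2^{\sum_j(w_j+\kappa)b_j}\,\mathbb P'(S\cap Q),
\]
and remove the piece $S\cap Q$. There are finitely many boxes, so the procedure terminates, and it is measurable if ties are broken in a fixed order. Maximality has two consequences.

First, comparison with $b=0$ shows that each piece has probability $\gtrsim2^{-(e+\gamma)n}$. By \eqref{fibre}, a box with all $b_j\ge(1-\kappa)n$ has probability $\lesssim2^{-(e+2\gamma)n}$. Hence $\min_jb_j\le(1-\kappa)n$.

Second, if $b_j+l\le n$, then within the piece each value of $[Z_j]_{b_j+l}$ has conditional probability at most $2^{-(w_j+\kappa)l}$. Thus, for each affine subspace $L\subset V_j$ of dimension at most $w_j$,
\begin{equation}\label{spread}
\mathbb P\big(\operatorname{dist}(Z_j,L)\le2^{-b_j-l}\mid\text{fibre, piece}\big)\lesssim2^{-\kappa l}.
\end{equation}

Refine so that $X$ lies in a piece with a deterministic vector $b$, and $b_j/n\to\bar b_j$. Call $j$ \emph{active} if $\bar b_j<1$. Let $X^0,\ldots,X^{e+1}$ be conditionally independent copies of $X$ given the fibre and the piece. Then (C2) and (C3) hold, and the vectors $2^{b_j}\Delta^i_j$ are bounded. Fix a large constant $l$. By \eqref{spread}, the following event has probability at least $1/2$: for all active $j$ and all $1\le i\le w_j+1$, the vector $2^{b_j}\Delta_j^i$ is at distance at least $2^{-l}$ from $\spa\{\Delta^1_j,\ldots,\Delta^{i-1}_j\}$. Condition on this event, and refine so that $t\to t_0\in T_0$ and $2^{b_j}\Delta^i_j\to z^i_j$.

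We now have a configuration with shape $b$, in which $z_j^1,\ldots,z_j^{w_j+1}$ are linearly independent for every active $j$. In case (a) there is only one space $E^\ell$, and $\dim E^\ell\ge\beta$ by \eqref{algebra}. In case (c), $E^\ell=V_+$ for every active $\ell$, and $\dim V_+\ge f_{\rho_{t_0}}(\alpha)\ge\beta$. In either case, $E^\ell=E$ is the same for all active $\ell$, and $\dim E\ge\beta$.

Consider the continuous non-decreasing functions
\[
\bar a_j(\tau):=\min\{c(\tau)+j\tau,1\},\qquad j>0.
\]
They all start from $c(0)\le1-\kappa$, and they all equal $1$ from some $\tau_*$ on. Apart from finitely many points, $(0,\tau_*)$ is a finite union of open intervals, on each of which some level $\ell$ leads. If $\ell$ is not active, then all $\bar a_j$ equal $1$ on that interval. If $\ell$ is active, we apply \eqref{walkcor} on a compact subinterval, where $a_j(\tau n)=\bar a_j(\tau)n+o(n)$. We add the resulting inequalities using the chain rule, and let the subintervals exhaust the intervals. This gives
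\[
H([Y]_n\mid t,[Y]_{c(0)n})\ge\dim E\cdot(1-c(0))n-o(n).
\]
Since $\dim E\ge\beta>\lambda$, this contradicts \eqref{slow}.

\emph{Step 3: case \textup{(b)}, choice of the jumps.} Let $V_+=V_h$. Start with $X^0=X$, and refine so that $t\to t_0\in T_0$. We add $X^1,\ldots,X^{e+1}$ one at a time. Each triple $(t,X^0,X^i)$ will be a configuration with a shape of its own, and it will provide a non-zero vector $z^i$ in one of the levels of $V_-$.

Suppose that $z^1,\ldots,z^{i-1}$ have been found. Their span $L$ is graded, and $\dim L\le e$. Let $\Pi_L$ be the orthogonal projection to $L$, and let $Y,Z$ refer to $X^0$. Under the current law, let $X^i$ be a conditionally independent copy of $X^0$ given
\[
\Lambda:=(t,[Y]_n,[\Pi_LZ]_n).
\]
Then (C2) and (C3) hold, and $|\Pi_L\Delta^i|\lesssim2^{-n}$.

We claim that $|\Delta^i_-|>2^{-(1-\kappa)n}$ with probability $1-o(1)$. For each value of $\Lambda$, select the conditionally most likely value of $[Z]_{(1-\kappa)n}$. Each fibre contains $O(2^{en})$ values of $\Lambda$. By \eqref{fibre}, the event that $Z$ lies in the selected cube has $\mathbb P$-probability
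\[
\lesssim2^{en}\cdot2^{\gamma n}\cdot2^{-(e+3\gamma)n}=2^{-2\gamma n}.
\]
The current law of $(t,X^0)$ is at most $n^{O(1)}\mathbb P$, so this event still has probability $o(1)$. The claim follows, because a ball of radius $2^{-(1-\kappa)n}$ meets $O(1)$ cubes of that generation.

Condition on the event in the claim. Refine so that the integers
\[
b_j:=\min\{n,\lfloor-\log|\Delta^i_j|\rfloor\},\qquad j\le0,
\]
are deterministic and form a shape for $(t,X^0,X^i)$. Then $c(0)\le1-\kappa$, and $z^i_j\ne0$ whenever $\bar b_j<1$. The function $c(\tau)+h\tau$ is strictly increasing, and takes the value $1$ at some $\tau_i>0$. Some level $\ell=\ell_i$ leads on an open interval $I_i\subset(0,\infty)$ with right endpoint $\tau_i$. As $\bar b_\ell\le c(\tau_i)<1$, the vector $z^i:=z^i_\ell$ is non-zero, and
\[
\Pi_Lz^i=\lim2^{b_\ell}(\Pi_L\Delta^i)_\ell=0.
\]

This completes the induction. Later refinements do not affect earlier shapes, so we end with $e+1$ configurations on a common probability space, and with mutually orthogonal vectors $z^1,\ldots,z^{e+1}$.

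\emph{Step 4: case \textup{(b)}, conclusion.} Let $E(i)=\spa\{P\rho(s)z^i:s\in U\}$. By \eqref{algebra}, the sum of these spaces has dimension $d\ge\beta$. Choose a basis of $V_+$ whose first $d$ vectors $v_1,\ldots,v_d$ each belong to some $E(i)$.

Fix $u_1<1$ so close to $1$ that, for every $i$, the corresponding function $c(\tau)+h\tau$ takes all the values in $[u_1,1)$ on $I_i$. Let $u_2\in(u_1,1)$, let $M$ be large, and put $x_\nu=u_1n+(\nu-1)M$ for as long as $x_\nu\le u_2n$.

Suppose that $v_m\in E(i)$, and write $F(m)=\R v_m$. Apply \eqref{walkbound} to $(t,X^0,X^i)$ and $F(m)$, choosing the $k_\nu$ so that $a_h(k_\nu)=x_\nu$. They form a progression of step $M/(h-\ell_i)$, and $k_\nu/n$ stays in a compact subinterval of $I_i$. We get
\begin{equation}\label{oneline}
\sum_\nu H\big([Y]_{x_{\nu+1}}\mid t,[Y]_{x_\nu},[Y^{F(m)}]_{x_{\nu+1}}\big)\ge(u_2-u_1)n-O(n/M)-o(n).
\end{equation}
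Up to $O(1)$ choices, knowing $[Y^{F(m)}]_{x_{\nu+1}}$ amounts to knowing all the coordinates of $Y$ in our basis, except the $m$th, with precision $2^{-x_{\nu+1}}$. The entropy of a tuple is at least the sum of the entropies of its entries, each conditioned on all the others. Adding \eqref{oneline} over $m=1,\ldots,d$ therefore yields
\[
H([Y]_n\mid t,[Y]_{u_1n})\ge d(u_2-u_1)n-O(n/M)-o(n).
\]
Compare this with \eqref{slow}, and let $n\to\infty$, then $M\to\infty$, and then $u_2\to1$. We obtain $d\le\lambda<\beta$, a contradiction.
\end{proof}

It remains to pass to Hausdorff dimension.

\begin{proof}[Proof of Theorem \ref{general}]
We may assume that $\Hd A>0$. Fix $0<\alpha<\Hd A$. By Frostman's lemma, and after a translation and a dilation, $A$ carries a probability measure $\mu$ supported in the unit ball, with $\mu(B(x,r))\lesssim r^\alpha$.

The function $t\mapsto f_{\rho_t}(\alpha)$ takes finitely many values. It is lower semicontinuous, since a limit of submodules of $\rho_t$, as $t\to t_0$, is a submodule of $\rho_{t_0}$. For each of its values $\beta$, the set $\{t:f_{\rho_t}(\alpha)\ge\beta\}$ is therefore open, and we exhaust it by compact sets $T_0$.

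Fix $\epsilon>0$. By Theorem \ref{discrete} and the Borel--Cantelli lemma, for a.e. $t\in T_0$ and $\mu$-a.e. $x$, we have $p_n(t,x)<2^{-(\beta-\epsilon)n}$ for all large $n$. The mass distribution principle, applied to $\pi_t\mu$, gives $\Hd\pi_t(A)\ge\beta-\epsilon$. Hence $\Hd\pi_t(A)\ge f_{\rho_t}(\alpha)$ for a.e. $t\in T$. Finally, let $\alpha$ increase to $\Hd A$ along a sequence, and note that each $f_{\rho_t}$ is $1$-Lipschitz.
\end{proof}

\end{document}
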